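\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Cdb}{\mathbb{C}}
\newcommand{\Ndb}{\mathbb{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Synthesis and amenability]{Spectral synthesis and amenability in function algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $C(X)$ is the only uniform algebra on $X$ with spectral synthesis.
Indeed every other uniform algebra contains a function whose powers generate distinct
closed ideals, and we find the best possible general lower bound for the gaps between
these ideals. It follows that a uniform algebra is selfadjoint if each of its closed
ideals has an approximate identity, bounded or not, or if it is approximately amenable.
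Weak amenability also forces selfadjointness for the algebras $R(X)$ on compact plane
sets, but it does not do so in general. We construct a separable, normal, weakly amenable
uniform algebra which is not selfadjoint, although every point of its character space
is a peak point.
\end{abstract}

\maketitle

\section{Introduction}

A {\em function algebra} is a closed subalgebra of a commutative $C^*$-algebra. For most of
this paper it will be a {\em uniform algebra} on a compact Hausdorff space $X$, that is, a
closed subalgebra of $C(X)$ which contains $1$ and separates points. Such an algebra is
{\em proper} if it is not $C(X)$, or equivalently if it is not selfadjoint.

Blecher and Read \cite{BRI,BR} have shown that much of the theory of $C^*$-algebras survives
in a general operator algebra, provided that one keeps to the ideals which have a contractive
approximate identity (cai). These ideals are generated by elements with positive real
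part, and they come with Urysohn and Tietze theorems. In a uniform algebra they
are the ideals of functions vanishing on a peak set, or on an intersection of peak sets.
We are concerned with the converse question, in the commutative case: how closely can the
ideal theory and the cohomology of a nonselfadjoint algebra imitate those of a $C^*$-algebra?

When the imitation comes with norm bounds the answer is classical. The theory of peak
sets shows that $A = C(X)$ if every closed ideal of $A$ has a bounded approximate identity, and
Sheinberg \cite{Sh} proved that $A = C(X)$ if $A$ is amenable. Many other
plausible characterizations of $C(X)$ have turned out to be false.
McKissick \cite{McK} found a proper normal uniform algebra. Cole \cite{Cole} found a proper
uniform algebra in which every maximal ideal has a cai (see also \cite{Bas}).
Feinstein \cite{F1} answered a question of Wilken \cite{Wil} with a proper uniform algebra
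in which every singleton is a set of synthesis, and Izzo \cite{Izzo} obtained such an example
of the form $R(X)$. To our knowledge, three questions in this circle
have remained open (see \cite{Dales,FH} for background). Can a proper uniform algebra
have spectral synthesis? Can it be approximately amenable, in the sense of
Ghahramani and Loy \cite{GL}? Can it be weakly amenable, in the sense of
Bade, Curtis and Dales \cite{BCD}?

We will show that the answers are no, no, and yes. The first two come from one theorem:
in every proper uniform algebra $A$ there is a function $f$ with
$$A \supsetneq \overline{fA} \supsetneq \overline{f^2 A} \supsetneq \overline{f^3 A} \supsetneq \cdots .$$
This is the analogue for uniform algebras of Malliavin's theorem on the failure of
synthesis in group algebras \cite{Mal}, in the strong form due to Rudin \cite{Rud}.
In the disk algebra one may take $f = z$. The point is that a general $A$ need not have any analytic
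structure, or even a nonzero point derivation. Nonetheless the distances from $f^n$ to
$f^{n+1}A$ can be made to dominate a multiple of any prescribed sequence which decays faster than
geometrically. McKissick's algebra shows that no more is true.

The paper is arranged as follows. Section 2 contains a perturbation theorem for
annihilating measures, valid for any closed subspace of $C(X)$. In Section 3 we apply
it to closed ideals and obtain our characterizations of $C(X)$. We also show there that these
do not extend to general operator algebras. Section 4, which is independent of Sections 2 and 3,
concerns weak amenability. We first prove that a proper $R(X)$ is never weakly amenable.
Feinstein \cite{F2} had constructed a particular $R(X)$ which is not weakly amenable although
it has no nonzero bounded point derivations. We then build a proper weakly amenable
algebra on a tower of finite coverings of a plane set.

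Here is our notation, together with the standard facts that we need (see \cite{Gam,Stout,Dales}).
Measures are finite complex regular Borel measures, with the total variation norm.
For a subspace $E$ of $C(X)$ we write $\mu|_E$ for the functional on $E$ given by $\mu$, and
$E^\perp$ for the measures with $\mu|_E = 0$. The zero set of $f$ in $X$ is $Z(f)$, and
$\Vert f \Vert_K$ is the supremum of $|f|$ on $K$. If $\int |f|^{-1} \, d|\mu| < \infty$, so
that in particular $|\mu|(Z(f)) = 0$, then $\mu/f$ denotes the measure $f^{-1} \mu$.
Area measure in the plane is written $m$. For compact $X \subset \Cdb$, the algebra $R(X)$ is
the closure in $C(X)$ of the rational functions with poles off $X$.

Let $A$ be a uniform algebra on $X$, and let $K \subset X$ be closed. Then $I(K)$ is the ideal
of functions in $A$ vanishing on $K$, and $J(K)$ is the ideal of those vanishing on a
neighborhood of $K$. We call $K$ a {\em set of synthesis} if $\overline{J(K)} = I(K)$, and
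$A$ has {\em spectral synthesis} if this holds for every closed $K$. The algebra is {\em normal} if
for any two disjoint closed subsets of $X$ it contains a function which is $0$ on the first and $1$ on the
second. In this case $X$ is the character space of $A$. Wilken \cite{Wil} showed
that $A$ is normal if every singleton is a set of synthesis.

A Banach algebra $A$ is {\em approximately amenable} if every bounded derivation from $A$ into a dual Banach
$A$-bimodule is the pointwise norm limit of a net of inner derivations. A commutative $A$ is
{\em weakly amenable} if the only bounded derivation $A \to A^*$ is zero. By \cite{BCD} the same is
then true with $A^*$ replaced by any symmetric Banach $A$-bimodule.

We record two well known facts.

\begin{lemma} \label{cauchy}
Let $\mu$ be a measure on $X$ and let $a \in C(X)$. Then $\int |a - \lambda|^{-1} \, d|\mu| < \infty$ for
$m$-almost every $\lambda \in \Cdb$. If the image measure $a_* \mu$ is nonzero, then
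$\int (a - \lambda)^{-1} \, d\mu \neq 0$ for all $\lambda$ in a set of positive area.
\end{lemma}

\begin{proof}
The first assertion follows from Fubini's theorem. The second says that a nonzero compactly supported measure in the plane
has a Cauchy transform which is not almost everywhere zero \cite[Section II.8]{Gam}.
\end{proof}

\begin{lemma} \label{div}
If $A$ is a normal uniform algebra and $f \in A$, then $J(Z(f)) \subset fA$.
\end{lemma}

\begin{proof}
Let $g \in A$ vanish on an open set $U \supset Z(f)$. Choose $h \in A$ equal to $1$ on $Z(f)$ and
to $0$ off $U$. No character annihilates both $f$ and $h$, so $1 = fu + hv$ for some $u, v \in A$.
Since $gh = 0$ we have $g = fug$.
\end{proof}

\section{Moving annihilating measures away from a zero set}

Throughout this section $E$ is a closed linear subspace of $C(X)$.
Our first lemma is a substitute for a Urysohn lemma. We cannot expect to find a function in the ball of $E$
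which is small on a given closed set and large on a given measure. However we can do so if we may first replace
the measure by another one defining the same functional on $E$, and may disregard the part of it lying on the closed set.
The proof uses the familiar principle from dual extremal problems, that an extremal function has
maximal modulus almost everywhere for an extremal measure.

\begin{lemma} \label{ury}
Let $K \subset X$ be closed, let $\varphi \in E^*$, and let $\eta > 0$. Then there exist $h \in E$
and a measure $\tau$ on $X$ such that:
\begin{itemize}
\item [(1)] $\Vert h \Vert \leq 1$ and $\Vert h \Vert_K \leq \frac{1}{16}$.
\item [(2)] $\tau|_E = \varphi$ and $\Vert \tau \Vert \leq 16 \Vert \varphi \Vert$.
\item [(3)] $|\tau| ( \{ |h| < \frac{1}{2} \} \setminus K ) < \eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Give $E$ the norm $N(a) = \max \{ \Vert a \Vert , 16 \Vert a \Vert_K \}$, and let $c$ be the norm of
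$\varphi$ with respect to $N$. Thus $c \leq \Vert \varphi \Vert$. The map $a \mapsto (a, 16 \, a|_K)$
embeds $(E,N)$ isometrically in $C(X) \oplus^\infty C(K)$. By the Hahn--Banach theorem there are
measures $\tau_0$ on $X$ and $\tau_1$ on $K$ with $\Vert \tau_0 \Vert + \Vert \tau_1 \Vert = c$, such that
$\tau = \tau_0 + 16 \tau_1$ represents $\varphi$. This gives (2).

Choose $h \in E$ with $N(h) \leq 1$ and $|\varphi(h)| > c - \eta/2$. Then (1) holds, and
$$\Vert \tau_0 \Vert + \Vert \tau_1 \Vert - \frac{\eta}{2} < |\varphi(h)| \leq \int |h| \, d|\tau_0| + \Vert \tau_1 \Vert .$$
Hence $\int (1 - |h|) \, d|\tau_0| < \eta/2$, and so $|\tau_0|(\{ |h| < \frac{1}{2} \}) < \eta$.
Since $\tau$ and $\tau_0$ agree off $K$, this proves (3).
\end{proof}

\begin{lemma} \label{step}
Let $f \in E$ and $\varphi \in E^*$, and let $t, \eta > 0$. Then there exist $g \in E$ and a measure $\sigma$ such that:
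\begin{itemize}
\item [(1)] $\Vert g - f \Vert \leq 4t$, and $|g - f| \leq t/4$ on $\{ |f| \geq t \}$.
\item [(2)] $\sigma$ is concentrated on $\{ |g| \geq t/2 \}$, and $\Vert \sigma \Vert \leq 16 \Vert \varphi \Vert$.
\item [(3)] $\Vert \varphi - \sigma|_E \Vert < \eta$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{ury} with $K = \{ |f| \geq t \}$. Put $g = f + 4th$, and let $\sigma$ be the restriction of $\tau$ to
$K \cup \{ |h| \geq \frac{1}{2} \}$. Then (1), (3) and the norm estimate in (2) are immediate.
On $K$ we have $|g| \geq t - t/4$, and on $\{ |h| \geq \frac{1}{2} \} \setminus K$ we have $|g| \geq 2t - t$.
\end{proof}

The number $\eta$ in this lemma is independent of $t$. So by iterating we can obtain any rate of decay we wish.

\begin{theorem} \label{pert}
Suppose that $f_0 \in E$ and $\mu_0 \in E^\perp$ satisfy $\int |f_0|^{-1} \, d|\mu_0| < \infty$.
Let $\epsilon > 0$, and let $W : (0,\infty) \to [0,\infty)$ be any nonincreasing function.
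Then there exist $f \in E$ and $\mu \in E^\perp$ with $\int |f|^{-1} \, d|\mu| < \infty$, such that
$$\Vert f - f_0 \Vert < \epsilon, \qquad \Vert \mu/f - \mu_0/f_0 \Vert < \epsilon, \qquad
\int W(|f|) \, d|\mu| < \infty .$$
\end{theorem}

\begin{proof}
By dominated convergence,
$$\beta(t) = \int \min \{ 1, t/|f_0| \} \, \frac{d|\mu_0|}{|f_0|}$$
tends to $0$ with $t$. Fix $t > 0$ with $8t < \epsilon$ and $65 \, \beta(t) < \epsilon/2$, and put $t_j = 2^{-j} t$ for $j \geq 0$.
Let $e_0 = |\mu_0|(\{ |f_0| < t \})$, so that $e_0/t \leq \beta(t)$. Choose positive numbers $e_1, e_2, \ldots$ so small that
\begin{equation} \label{small}
64 \sum_{j \geq 1} \frac{e_j}{t_j} < \frac{\epsilon}{2} , \qquad \sum_{j \geq 1} e_j \, W(t_j/4) < \infty .
\end{equation}

We will construct $f_j \in E$, and measures $\rho_j$ concentrated on $K_j = \{ |f_j| \geq t_j \}$, with
$\Vert \rho_j|_E \Vert \leq e_j$. Let $\rho_0$ be the restriction of $\mu_0$ to $K_0$. This has the required property since $\mu_0 \in E^\perp$.
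Given $f_j$ and $\rho_j$, apply Lemma \ref{step} to $f_j$ and $\varphi = - \rho_j|_E$, with $t_j$ and $e_{j+1}$ in the roles of $t$ and $\eta$.
Call the resulting function and measure $f_{j+1}$ and $\sigma_j$, and set $\rho_{j+1} = \rho_j + \sigma_j$.
By (1) of that lemma $K_j \subset K_{j+1}$. By (2), $\sigma_j$ is concentrated on $K_{j+1}$ and $\Vert \sigma_j \Vert \leq 16 e_j$.
By (3), $\Vert \rho_{j+1}|_E \Vert \leq e_{j+1}$. This completes the construction.

Since $\Vert f_{j+1} - f_j \Vert \leq 4 t_j$, the $f_j$ converge to some $f \in E$ with $\Vert f - f_0 \Vert \leq 8t < \epsilon$.
The $\rho_j$ converge in norm to $\mu = \rho_0 + \sum_{j \geq 0} \sigma_j$, and $\mu \in E^\perp$ because $e_j \to 0$.
As the sets $K_j$ increase, on $K_j$ we have
$$|f - f_j| \leq \sum_{l \geq j} \frac{t_l}{4} = \frac{t_j}{2} \leq \frac{|f_j|}{2} .$$
Thus $|f| \geq t_j/4$ on $K_{j+1}$, which carries $\sigma_j$. On $K_0$, which carries $\rho_0$, we have $|f| \geq t/2$ and
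$|f^{-1} - f_0^{-1}| \leq t \, |f_0|^{-2}$. It follows from (\ref{small}) that $\int |f|^{-1} \, d|\mu| < \infty$, and that
\begin{align*}
\Vert \mu/f - \mu_0/f_0 \Vert & \leq \int_{X \setminus K_0} \frac{d|\mu_0|}{|f_0|} + \int_{K_0} \frac{t \, d|\mu_0|}{|f_0|^2}
+ 64 \sum_{j \geq 0} \frac{e_j}{t_j} \\
& \leq 65 \, \beta(t) + \frac{\epsilon}{2} < \epsilon .
\end{align*}
Similarly $\int W(|f|) \, d|\mu| \leq W(t/2) \, \Vert \mu_0 \Vert + 16 \sum_{j \geq 0} e_j \, W(t_j/4) < \infty$.
\end{proof}

\section{Closed ideals in function algebras}

\subsection{Powers of a principal ideal}

We now bring in the multiplication.

\begin{theorem} \label{mall} {\rm (A Malliavin theorem for uniform algebras)} \
Let $A$ be a proper uniform algebra, and let $(\epsilon_n)_{n \geq 0}$ be positive numbers with $\epsilon_n^{1/n} \to 0$.
Then there exist $f \in A$ and $c > 0$ such that
$$\dist(f^n , f^{n+1} A) \geq c \, \epsilon_n , \qquad n \geq 0 .$$
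In particular, the closed ideals $\overline{f^n A}$ are all distinct. Given any $a \in A$ with $\bar{a} \notin A$,
there is a scalar $\lambda$ such that $f$ may be chosen arbitrarily close to $a - \lambda$.
\end{theorem}

\begin{proof}
By the Stone--Weierstrass theorem there is an $a \in A$ with $\bar{a} \notin A$. For any such $a$, choose $\mu_0 \in A^\perp$ with
$\int \bar{a} \, d\mu_0 \neq 0$. Then $a_* \mu_0 \neq 0$. By Lemma \ref{cauchy} there is a $\lambda$ for which $f_0 = a - \lambda$ satisfies
$$\int |f_0|^{-1} \, d|\mu_0| < \infty, \qquad \int f_0^{-1} \, d\mu_0 \neq 0 .$$
The function $W(t) = \sup_{n \geq 0} \epsilon_n \, t^{-n-1}$ is finite and nonincreasing on $(0,\infty)$.
Apply Theorem \ref{pert} with this $W$ and any positive $\epsilon < | \int f_0^{-1} \, d\mu_0 |$. We obtain $f \in A$ within $\epsilon$ of $f_0$,
and $\mu \in A^\perp$, such that
$$\alpha = \int f^{-1} \, d\mu \neq 0, \qquad M = \int W(|f|) \, d|\mu| < \infty .$$
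The measure $\nu_n = \mu/f^{n+1}$ has norm at most $M/\epsilon_n$. For $u \in A$ we have
$$\int (f^n - f^{n+1} u) \, d\nu_n = \int f^{-1} \, d\mu - \int u \, d\mu = \alpha .$$
Hence $\Vert f^n - f^{n+1} u \Vert \geq |\alpha| \, \epsilon_n / M$.
\end{proof}

{\bf Remark.} The condition on $(\epsilon_n)$ cannot be weakened. Let $A$ be a proper normal uniform algebra, such as McKissick's, and let $f \in A$
and $t > 0$. Choose $w \in A$ equal to $1$ on $\{ |f| \leq t/2 \}$ and to $0$ on $\{ |f| \geq t \}$. By Lemma \ref{div} we have $1 - w \in fA$, and so
$$\dist(f^n, f^{n+1} A) \leq \Vert f^n w \Vert \leq t^n \Vert w \Vert .$$
Thus $\dist(f^n, f^{n+1} A)^{1/n} \to 0$ for every $f \in A$.

\subsection{Characterizations of $C(X)$}

If $f$ has nonnegative real part then $f = \lim_n f \cdot f^{1/n}$, and the roots lie in $\overline{fA}$ (see \cite[Section 1]{BR}).
So such an $f$ belongs to $\overline{f^2 A}$. Item (5) below says that this property of real positive elements extends to all elements
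only in the selfadjoint case.

\begin{theorem} \label{char}
Let $A$ be a uniform algebra on $X$. The following are equivalent:
\begin{itemize}
\item [(1)] $A = C(X)$.
\item [(2)] $A$ has spectral synthesis.
\item [(3)] Every proper closed ideal of $A$ is an intersection of maximal ideals.
\item [(4)] Every closed ideal of $A$ has a (possibly unbounded) approximate identity.
\item [(5)] $f \in \overline{f^2 A}$ for every $f \in A$.
\item [(6)] For every $f \in A$ there is an $n \in \Ndb$ with $f^n \in \overline{f^{n+1} A}$.
\item [(7)] $A$ is approximately amenable.
\end{itemize}
\end{theorem}

\begin{proof}
It is well known that $C(X)$ has all of these properties (it is even amenable). Clearly (5) implies (6), and (6) implies (1) by Theorem \ref{mall}.

(2) $\Rightarrow$ (5) \ By Wilken's theorem $A$ is normal. Applying Lemma \ref{div} to $f^2$ gives
$f \in I(Z(f)) = \overline{J(Z(f))} \subset \overline{f^2 A}$.

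(3) $\Rightarrow$ (5) \ Every maximal ideal containing $f^2$ contains $f$.

(4) $\Rightarrow$ (5) \ If $(e_t)$ is an approximate identity for $\overline{fA}$, then $f = \lim_t f e_t \in \overline{f^2 A}$.

(7) $\Rightarrow$ (5) \ As in Sheinberg's theorem, we use Hilbert modules. Suppose that $f \notin \overline{f^2 A}$, and choose a measure $\nu$ which annihilates $f^2 A$ but not $f$.
For $k = 0,1,2$ let $H_k$ be the closure of $f^k A$ in $L^2(|\nu|)$. These subspaces decrease, they are invariant under the multiplication operators
$M_a$ for $a \in A$, and $M_f H_k \subset H_{k+1}$ for $k = 0,1$. Since integration against $\nu$ is continuous on $L^2(|\nu|)$, we have $f \in H_1 \setminus H_2$.

For $k = 0,1$ let $P_k$ be the projection onto $L_k = H_k \ominus H_{k+1}$, and put $\pi_k(a) = P_k M_a|_{L_k}$. Then $\pi_k$ is a contractive
representation of $A$ with $\pi_k(f) = 0$. These representations make $B(L_0,L_1)$ a dual Banach $A$-bimodule, with the trace class operators as predual.
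The map $D(a) = P_1 M_a|_{L_0}$ is a bounded derivation into it, since
$$D(ab) = \pi_1(a) D(b) + D(a) \pi_0(b) , \qquad a, b \in A .$$
Every inner derivation into this bimodule vanishes at $f$. On the other hand $1 - P_0 1 \in H_1$, so that $D(f) P_0 1 = P_1 f \neq 0$.
Thus $D$ is not a pointwise limit of inner derivations.
\end{proof}

In a normal algebra the failure of synthesis can be localized. The {\em essential set} of $A$ is the smallest closed set carrying all
the measures in $A^\perp$. Every continuous function vanishing on it belongs to $A$.

\begin{corollary} \label{local}
Let $A$ be a normal uniform algebra on $X$. Every open set $U$ which meets the essential set of $A$ contains a compact set which is not a set of synthesis.
\end{corollary}

\begin{proof}
There is a $\mu_0 \in A^\perp$ with $|\mu_0|(U) > 0$. By normality there is a $\chi \in A$ with $\supp \chi \subset U$ and $\chi \mu_0 \neq 0$.
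The functions $e^{i \, {\rm Re} \, a}$, for $a \in A$, span a dense subalgebra of $C(X)$. Hence $a_*(\chi \mu_0) \neq 0$ for some $a \in A$.
By Lemma \ref{cauchy}, some $f_0 = a - \lambda$ satisfies $\int |f_0|^{-1} \, d|\mu_0| < \infty$ and $\int \chi f_0^{-1} \, d\mu_0 \neq 0$.
Theorem \ref{pert} now gives $f \in A$ and $\mu \in A^\perp$ with $\int |f|^{-2} \, d|\mu| < \infty$ and $\int \chi f^{-1} \, d\mu \neq 0$.

Let $K = Z(f) \cap \supp \chi$. If $g \in J(K)$ then $g \chi \in J(Z(f)) \subset f^2 A$. So the measure $\chi \mu / f^2$ annihilates $J(K)$.
It does not annihilate $f$, which lies in $I(K)$.
\end{proof}

\subsection{Nonunital algebras and matrix functions}

No identity or approximate identity is needed for the characterization in (5) above.

\begin{corollary} \label{nonu}
A function algebra $A$ is selfadjoint iff $g \in \overline{g^2 A}$ for every $g \in A$, and iff every closed ideal of $A$ has an approximate identity.
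\end{corollary}

\begin{proof}
A $C^*$-algebra has the last property. The last property implies the middle one, as we see by considering the closed ideal generated by $g$.

Suppose that $A$ is not selfadjoint. By Theorem \ref{char} we may assume that $A$ is nonunital. Its unitization $A^1$ is not selfadjoint either, since closed ideals of $C^*$-algebras are selfadjoint.
So $A^1$ is a proper uniform algebra on the spectrum of the $C^*$-algebra which it generates, and there is an $f \in A^1$ outside $J = \overline{f^2 A^1}$.
If $f \in A$ put $g = f$. Otherwise $f^2 \notin A$, since $A$ is the kernel of a character of $A^1$, and so there is a $g \in A$ with $g - f \in \Cdb f^2$.
In either case $g^2 \in J$ and $g \notin J$, so that $g \notin \overline{g^2 A}$.
\end{proof}

{\bf Remark.} These results do not extend to operator algebras, not even to commutative algebras of $2 \times 2$ matrix functions, and not even up to isomorphism.
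Let $A_k \cong \Cdb^2$ be the span in $M_2$ of the identity and the idempotent $e_{11} + k e_{12}$. Let $A$ be the unitization of the $c_0$-sum $A_0$ of $A_1, A_2, \ldots$.
A closed ideal of $A$ which is not contained in $A_0$ has an identity. A closed ideal contained in $A_0$ is a $c_0$-sum of ideals of the $A_k$, and the
identities of its finite partial sums form an approximate identity. Thus $A$ satisfies (4) of Theorem \ref{char}. However its idempotents are unbounded, so it is not isomorphic to a $C^*$-algebra.

\section{Weak amenability and peak points}

\subsection{Plane sets}

The algebra $R(X)$ may be proper and yet have no nonzero bounded point derivations \cite{Wer}. Nevertheless differentiation is always bounded in the mean.

We will use the Beurling transform
$B\nu(\lambda) = {\rm p.v.} \int (z - \lambda)^{-2} \, d\nu(z)$ of a measure $\nu$ on $\Cdb$. By Calder\'on--Zygmund theory \cite{CZ,Stein}, this principal value exists
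$m$-almost everywhere, $m(\{ |B\nu| > s \}) \leq C \Vert \nu \Vert / s$ for $s > 0$, and $g \mapsto B(gm)$ is bounded on $L^2(m)$.
The observation that we need is that in the usual proof of the weak type inequality, one exceptional set serves for all measures dominated by a fixed one.

\begin{theorem} \label{planar}
Let $X \subset \Cdb$ be compact with $R(X) \neq C(X)$. Then there are a Borel set $S \subset X$ of positive area and a constant $C$ such that
$$\int_S |r'| \, dm \leq C \, \Vert r \Vert_X$$
for every rational function $r$ with poles off $X$. Consequently, $R(X)$ is not weakly amenable.
\end{theorem}

\begin{proof}
Let $0 \neq \mu \in R(X)^\perp$, and write $\hat{\mu}(\lambda) = \int (z - \lambda)^{-1} \, d\mu(z)$. This vanishes off $X$. So by Lemma \ref{cauchy} there are a number $c > 0$ and a Borel set $G \subset X$
of positive area on which this integral converges absolutely and $|\hat{\mu}| \geq c$.

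Fix $\alpha > 9 \Vert \mu \Vert / m(G)$. Let $(Q_j)$ be the maximal half-open dyadic squares with $|\mu|(Q_j) > \alpha \, m(Q_j)$.
These are disjoint, $|\mu|(Q_j) \leq 4 \alpha \, m(Q_j)$, and $|\mu| \leq \alpha m$ off their union. Since $\sum_j m(Q_j) \leq \Vert \mu \Vert / \alpha$, the set
$S = G \setminus \bigcup_j 3Q_j$ has positive area.

Let $h \in C(X)$ with $\Vert h \Vert \leq 1$. Let $g$ be the density of $h \mu$ off $\bigcup_j Q_j$, and the constant $(h\mu)(Q_j)/m(Q_j)$ on $Q_j$. Then
$$h \mu = g m + \sum_j \beta_j ,$$
where $\beta_j$ is concentrated on $Q_j$, $\beta_j(Q_j) = 0$, and $\sum_j \Vert \beta_j \Vert \leq 2 \Vert \mu \Vert$.
We have $|g| \leq 4 \alpha$ and $\Vert g \Vert_1 \leq \Vert \mu \Vert$, so that $\Vert g \Vert_2^2 \leq 4 \alpha \Vert \mu \Vert$.
If $Q_j$ has center $z_j$ and side $\ell_j$, then off $3Q_j$ the function $|B \beta_j(\lambda)|$ is at most an absolute constant times $\ell_j |\lambda - z_j|^{-3} \Vert \beta_j \Vert$.
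So its integral over $S$ is at most an absolute constant times $\Vert \beta_j \Vert$.
By the weak type inequality, $B(h\mu) = B(gm) + \sum_j B \beta_j$ with convergence in measure. Hence there is a constant $C_1$ such that
\begin{equation} \label{cz}
\int_S |B(h \mu)| \, dm \leq C_1 \Vert h \Vert , \qquad h \in C(X) .
\end{equation}

If $r$ is rational with poles off $X$, and $\lambda \in S$, then the same is true of
$(r(z) - r(\lambda) - r'(\lambda)(z - \lambda))/(z - \lambda)^2$. This function is therefore annihilated by $\mu$. So for almost every $\lambda \in S$,
$$r'(\lambda) \, \hat{\mu}(\lambda) = \int \frac{r(z) - r(\lambda)}{(z - \lambda)^2} \, d\mu(z) = B(r\mu)(\lambda) - r(\lambda) \, B\mu(\lambda) .$$
By (\ref{cz}) we obtain $\int_S |r'| \, dm \leq 2 C_1 c^{-1} \Vert r \Vert_X$.

It follows that the formula $D(r)(h) = \int_S r' h \, dm$ defines a bounded derivation $D : R(X) \to R(X)^*$. It is nonzero since $D(z)(1) = m(S)$.
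\end{proof}

\subsection{A covering of the punctured plane}

To destroy all derivations we will pass to coverings on which $dz = a \, db - b \, da$ for functions $a, b$ of small norm. They are modeled on the Fermat curve $a^6 + b^6 = 1$.

Let $\wp$ be the Weierstrass function satisfying $(\wp')^2 = 4 \wp^3 - 16$. Let $\Lambda$ be its period lattice and $P$ its zero set. The zeros are simple, and $P$ consists of two cosets of $\Lambda$.
The function $q = 1/\wp$ is holomorphic on $\Cdb \setminus P$. For some constant $C$ it satisfies
\begin{equation} \label{q}
(q')^2 = 4q - 16 q^4 , \qquad q'' = 2 - 32 q^3 , \qquad |q(w)| \leq \frac{C}{\dist(w,P)} .
\end{equation}
Define $\Sigma$ to be the set of $(w,a,b) \in (\Cdb \setminus P) \times \Cdb^2$ for which
\begin{equation} \label{sig}
a^6 + b^6 = 1 , \qquad (ab)^2 = q(w) , \qquad 2ab \, (a^6 - b^6) = q'(w) .
\end{equation}
We will abbreviate $u = ab$ and $v = a^6 - b^6$. The first equation gives $v^2 = 1 - 4 u^6$.

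\begin{lemma} \label{cover}
Over a sufficiently small disk about any point of $\Cdb \setminus P$, the set $\Sigma$ is the disjoint union of the graphs of twelve holomorphic maps $w \mapsto (a(w), b(w))$.
There is a constant $C$ such that
$$\max \{ |a|^2 , |b|^2 \} \leq C \, \dist(w,P)^{-1/2} , \qquad (w,a,b) \in \Sigma .$$
\end{lemma}

\begin{proof}
We first count the points over $w$. If $q(w) = 0$ then $q'(w) = 0$, and the solutions of (\ref{sig}) are the twelve points with $ab = 0$ and $a^6 + b^6 = 1$.
If $q(w) \neq 0$ there are two choices for $u$. Each determines $v = q'(w)/2u$, and by (\ref{q}) we have $v^2 = 1 - 4u^6 \neq 1$. There are then six choices for $a$ with $a^6 = (1+v)/2$,
and for each of them $b = u/a$ satisfies $b^6 = (1-v)/2$. So again there are twelve points.

Through any point of $\Sigma$ take the local holomorphic solution of $a' = -b^5$, $b' = a^5$. Along it $a^6 + b^6$ is constant, $u' = v$, and $v' = -12 u^5$. Hence
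$$(u^2)' = 2uv , \qquad (u^2)'' = 2 v^2 - 24 u^6 = 2 - 32 (u^2)^3 .$$
Thus $u^2$ and $q$ satisfy the same second order equation with the same initial data. So $u^2 = q$, and the graph of the solution lies in $\Sigma$. The twelve graphs through a given fiber are disjoint
near that fiber, and by the count above they exhaust $\Sigma$ there.

For the estimate suppose that $|a| \geq |b|$. Either $|a|^6 \leq 2$, or $|b|^6 \geq |a|^6/2$. So $|a|^2 \leq 2 + 2|ab| = 2 + 2 |q(w)|^{1/2}$. Now use (\ref{q}) and the fact that $\dist(w,P)$ is bounded.
\end{proof}

We need one more classical function. The Weierstrass sigma function of $\Lambda$, multiplied by a suitable factor $e^{\kappa w^2}$, is an entire function $s$ with simple zeros exactly on $\Lambda$,
such that $|s(w)| \, e^{-\gamma |w|^2}$ is $\Lambda$-periodic for some $\gamma > 0$. Fix $w_0 \in P$ and put $g(w) = s(w - w_0)$. Then $g$ has no zeros off $P$, and
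\begin{equation} \label{g}
\log |g(w)| = \gamma \, |w - w_0|^2 + \log \dist(w, w_0 + \Lambda) + O(1) , \qquad w \in \Cdb \setminus P .
\end{equation}

\subsection{A proper weakly amenable uniform algebra}

The idea of adjoining algebraic functions to a Swiss cheese algebra, and of averaging over fibers to see that the result is proper, is due to Cole \cite{Cole}. So is the use of roots to create peak points.
The new ingredient below is the covering $\Sigma$. What matters about it is that the exponent $\frac{1}{2}$ in Lemma \ref{cover} is less than $1$.

\begin{theorem} \label{wa}
There is a uniform algebra $A$ on a compact metrizable space $Y$ such that:
\begin{itemize}
\item [(1)] $A \neq C(Y)$.
\item [(2)] $A$ is weakly amenable.
\item [(3)] $Y$ is the character space of $A$, and every point of $Y$ is a peak point. Thus every maximal ideal of $A$ has a cai.
\item [(4)] $A$ is normal.
\end{itemize}
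\end{theorem}

\begin{proof}
By McKissick's theorem \cite{McK,Kor}, one may remove from the closed unit disk a sequence of open disks, whose radii have sum at most $\frac{1}{4}$, so as to leave a set $X_0$ with $R(X_0)$ normal.
For $N \in \Ndb$ consider the open disks of radius $N^{-5/2}$ centered at the points $p/N$, where $p \in P$ and $|p| \leq 2N$. There are $O(N^2)$ of these, so their radii have sum $O(N^{-1/2})$.
Choose $N_1 < N_2 < \cdots$ so that the disks belonging to all the $N_n$ have radii with sum at most $\frac{1}{4}$. Remove these disks from $X_0$, and call the remaining compact set $X$. Then $R(X)$ is normal, and
\begin{equation} \label{far}
\dist(N_n z, P) \geq N_n^{-3/2} , \qquad z \in X, \; n \in \Ndb .
\end{equation}

Let $Y$ be the set of points $(z, (a_n,b_n,c_n)_{n \in \Ndb})$ of $X \times (\Cdb^3)^{\Ndb}$ such that
\begin{equation} \label{Y}
(N_n z, a_n, b_n) \in \Sigma , \qquad c_n^{N_n^3} \, g(N_n z) = 1 , \qquad n \in \Ndb .
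\end{equation}
This set is closed and each coordinate is bounded on it, so it is compact and metrizable. Its fiber over a point of $X$ is a product of nonempty finite sets.
We regard $z, a_n, b_n, c_n$ as functions on $Y$, and $R(X)$ as a subalgebra of $C(Y)$. Let $A$ be the uniform algebra generated by $R(X)$ and all the $a_n, b_n, c_n$.
By Runge's theorem $R(X)$ contains every function holomorphic near $X$. In particular it contains $q(N_n z)$, $q'(N_n z)$ and $g(N_n z)$.

(1) \ We recall the standard argument that $\bar{z} \notin R(X)$. Enumerate all the removed disks, and let $X_k$ be the closed unit disk with the first $k$ of them removed.
Then $X_k$ has area at least $3\pi/4$, and is bounded by finitely many arcs of total length at most $3 \pi$. A rational function $r$ with poles off $X$ has its poles off $X_k$ for large $k$.
For such $k$, Green's formula gives $\int_{\partial X_k} (\bar{z} - r) \, dz = 2i \, m(X_k)$, so that $\Vert \bar{z} - r \Vert_{X_k} \geq \frac{1}{2}$. Letting $k \to \infty$ shows that $\dist(\bar{z}, R(X)) \geq \frac{1}{2}$.

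Let $F$ be a polynomial in $a_j, b_j, c_j$ for $j \leq n$, whose coefficients are rational functions of $z$ with poles off $X$. Such $F$ are dense in $A$.
Let $\tilde{F}(z)$ be the average of $F$ over the finitely many solutions of the first $n$ systems in (\ref{Y}). By Lemma \ref{cover}, and since $g$ has no zeros off $P$, these solutions are locally holomorphic functions of $z$.
So $\tilde{F}$ is holomorphic near $X$. Hence $\Vert \bar{z} - F \Vert_Y \geq \Vert \bar{z} - \tilde{F} \Vert_X \geq \frac{1}{2}$, and $\bar{z} \notin A$.

(2) \ Let $D : A \to A^*$ be a bounded derivation. We have $D(h(z)) = h'(z) Dz$ for rational $h$ with poles off $X$. By Runge's theorem on a compact neighborhood of $X$, the same holds for every $h$ holomorphic near $X$.

Fix $n$, and write $N, a, b$ for $N_n, a_n, b_n$. As before let $u = ab$ and $v = a^6 - b^6$. Put
$$\theta = a \, Db - b \, Da , \qquad \xi = \theta - N \, Dz .$$
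We claim that $\xi = 0$. From $a^6 + b^6 = 1$ we get $a^5 Da + b^5 Db = 0$, and therefore
\begin{equation} \label{dab}
Da = - b^5 \theta , \qquad Db = a^5 \theta .
\end{equation}
It follows that $Du = v \theta$ and $Dv = -12 u^5 \theta$. Applying $D$ to the identity $u^2 = q(Nz)$ gives $2uv \, \theta = 2Nuv \, Dz$. Applying it to the identity $2uv = q'(Nz)$, and using (\ref{q}),
gives $(2 - 32 u^6) \theta = N (2 - 32 u^6) Dz$. That is,
$$uv \, \xi = 0 , \qquad u^6 \xi = \tfrac{1}{16} \, \xi .$$
Hence $0 = u^6 v^2 \xi = u^6 (1 - 4u^6) \xi = \frac{3}{64} \, \xi$, which proves the claim.

By Lemma \ref{cover} and (\ref{far}) we have $\Vert a_n \Vert \Vert b_n \Vert \leq C N_n^{3/4}$. So the claim gives
$$\Vert Dz \Vert \leq \frac{2}{N_n} \Vert D \Vert \Vert a_n \Vert \Vert b_n \Vert \leq 2C \, \Vert D \Vert \, N_n^{-1/4}$$
for every $n$. Thus $Dz = 0$, and $D$ vanishes on $R(X)$. By the claim and (\ref{dab}), $Da_n = Db_n = 0$.
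Finally, applying $D$ to the equation for $c_n$ in (\ref{Y}) and multiplying by $c_n$ gives $N_n^3 \, Dc_n = 0$. So $D = 0$.

(3) \ A character of $A$ restricts on $R(X)$ to evaluation at a point of $X$. Its values at $z, a_n, b_n, c_n$ then satisfy (\ref{Y}), so it is evaluation at a point of $Y$.

Let $\rho$ be a probability measure on $Y$ representing evaluation at $y \in Y$, and let $z_0 = z(y)$. By (\ref{g}) and (\ref{far}) we have $\log |g(N_n z)| = \gamma N_n^2 |z|^2 + O(N_n)$ uniformly on $X$. So
$$|c_n| = 1 - \gamma \, |z|^2 / N_n + O(N_n^{-2})$$
uniformly on $Y$. Since $|c_n(y)| \leq \int |c_n| \, d\rho$, letting $n \to \infty$ gives $\int |z|^2 \, d\rho \leq |z_0|^2$. As $\int z \, d\rho = z_0$, this forces $\int |z - z_0|^2 \, d\rho = 0$.
Thus $\rho$ is concentrated on the fiber over $z_0$.

Each coordinate function $h$ takes only finitely many values on this fiber. So the indicator function of $\{ h = h(y) \}$ agrees there with a polynomial in $h$,
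and therefore has integral $1$. Hence $\rho$ is the point mass at $y$. Since $Y$ is metrizable, a point with a unique representing measure is a peak point \cite[Section II.11]{Gam}.

(4) \ Since $Y$ is the character space, it suffices to show that $A$ is regular (see \cite[Section 4.1]{Dales}). That is, given $y \in Y$ and a neighborhood $V$ of $y$, we need a function in $A$ which vanishes off $V$ but not at $y$.
Let $z_0 = z(y)$. Choose $n$, and an open disk $U$ about $z_0$, so that the solutions of the first $n$ systems in (\ref{Y}) form finitely many disjoint holomorphic sheets over $U$, and so that $V$ contains every point of $Y$
over $U$ which lies on the same sheet as $y$. For each other sheet $k$, choose a coordinate $h_k$ among $a_j, b_j, c_j$, $j \leq n$, whose expression $\psi_k(z)$ on that sheet satisfies $\psi_k(z_0) \neq h_k(y)$.

Choose $\chi \in R(X)$ with $\chi(z_0) = 1$ and $\supp \chi \subset U$. The functions $\chi \psi_k$, extended by zero, belong locally to $R(X)$. So they belong to $R(X)$ by Bishop's localization theorem \cite[Section II.10]{Gam}.
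Then $\chi \prod_k (\chi h_k - \chi \psi_k)$ is in $A$, is nonzero at $y$, and vanishes off $V$.
\end{proof}

{\bf Remark.} By Theorem \ref{char}, this algebra is not approximately amenable, and it has closed ideals with no approximate identity of any kind.
Thus Sheinberg's theorem remains true for approximate amenability, but not for weak amenability, even in the presence of both McKissick's and Cole's conditions.

\end{document}
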